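\documentclass[a4paper,11pt]{amsart}

\usepackage{amssymb,amsmath,url,hyperref}
\usepackage[inner=3cm,outer=3cm,top=3cm,bottom=3cm,includehead,includefoot]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}

\renewcommand\leq{\leqslant}
\renewcommand\geq{\geqslant}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PSp}{PSp}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SO}{SO}
\newcommand{\POm}{\mathrm{P}\Omega}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bN}{\mathbf{N}}
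\newcommand{\bP}{\mathbf{P}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}

\title{The $k(GV)$-problem and Brauer's $k(B)$-conjecture in characteristic two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given a block $B$ of a finite group with defect group $D$, does $B$ have at most $|D|$ irreducible characters? Brauer conjectured that it does, and for $p$-soluble groups this is equivalent to the coprime $k(GV)$-problem. In this paper, we prove Brauer's conjecture for all $2$-blocks of finite groups. The proof uses the classification of finite simple groups and the recently announced proof of the blockwise Alperin weight conjecture. One of its main steps, which is independent of the weight conjecture, is the bound $k(GV)\leq |G|_2|V|$ for every finite group $G$ and every finite faithful $G$-module $V$ of characteristic $2$.
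\end{abstract}

\section{Introduction}

Let $G$ be a finite group and $p$ a prime. We write $k(G)$ for the number of conjugacy classes of $G$, and $k(B)$ for the number of ordinary irreducible characters in a $p$-block $B$ of $G$. \emph{Brauer's $k(B)$-conjecture} \cite{Bra} asserts that $k(B)\leq |D|$, where $D$ is a defect group of $B$. Brauer and Feit \cite{BF} proved that $k(B)\leq \frac14|D|^2+1$. In this paper, we consider the conjecture for $p=2$.

For $p$-soluble groups, Nagao \cite{Nag} reduced the conjecture to the \emph{$k(GV)$-problem}: if $V$ is a finite faithful $\mathbb{F}_pG$-module and $p\nmid |G|$, then the affine group $GV$ has at most $|V|$ conjugacy classes. This was proved for $|G|$ odd by Gluck \cite{Glu}, for large $p$ by Robinson and Thompson \cite{RT}, and in general by Gluck, Magaard, Riese and Schmid \cite{GMRS}. The solution depends on finding regular orbits, or vectors with similar properties, for groups that are close to simple.

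Much less is available when $p$ divides $|G|$. Fawcett, O'Brien and Saxl \cite{FOS}, citing the connection with Brauer's conjecture, determined the regular orbits of the covering groups of $S_n$ and $A_n$ in this case. Bounds for $k(GV)$ for various classes of non-coprime modules were obtained by Guralnick and Tiep \cite{GT}, Keller \cite{Kel} and Guralnick and Mar\'oti \cite{GM}; see also Robinson \cite{Rob}. As for blocks, Malle \cite{Mal} showed that a block of a quasisimple group is not a minimal counterexample when $p\geq5$. His methods leave open the isolated $2$-blocks of groups of Lie type, and he observes that no reduction of the conjecture to quasisimple groups had been found. For $2$-blocks, the conjecture is known for various families of defect groups (cf.\ \cite{Sam}), and for abelian defect groups it follows from \cite{KM} and Ruhstorfer's proof of the Alperin--McKay conjecture \cite{Ruh}. The following is our main result.

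\begin{thm}\label{main}
If $B$ is a $2$-block of a finite group with defect group $D$, then $k(B)\leq |D|$.
\end{thm}

The proof relies on the classification of finite simple groups. It also relies on the numerical blockwise Alperin weight conjecture for $p=2$, a proof of which is given in the recent preprint \cite{OAI}. We use \cite{OAI} only in Lemma \ref{awc}. Without it, what we prove is that the weight conjecture for all $2$-blocks implies the $k(B)$-conjecture for all $2$-blocks.

Our starting point is a general result about group actions. If a finite group $G$ acts on a finite set $\Omega$, then we define
$$\kappa(G,\Omega):=\sum_{\omega}k(G_\omega),$$
where $\omega$ ranges over a set of orbit representatives. We write $n_2$ and $n_{2'}$ for the $2$-part and the odd part of an integer $n$.

\begin{thm}\label{odd}
Let $G$ be a finite group acting on a finite set $\Omega$. Then $G$ has a subgroup $H$ of odd order for which $\kappa(G,\Omega)\leq |G|_2\,\kappa(H,\Omega)$.
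\end{thm}

Since $k(GV)=\kappa(G,\Irr(V))$, Theorem \ref{odd} and Gluck's theorem yield a non-coprime version of the $k(GV)$-theorem.

\begin{cor}\label{kgv}
If $V$ is a finite faithful $\mathbb{F}_2G$-module, then $k(GV)\leq |G|_2|V|$.
\end{cor}

The factor $|G|_2$ cannot be omitted, since $k(S_4)=5$. No regular orbits of $G$ are needed, and indeed there may be none. Instead, we cover each simple group by the conjugates of a few subgroups whose orders have small $2$-parts.

Corollary \ref{kgv} removes the normal $2$-subgroups from a minimal counterexample to Theorem \ref{main}, and the weight conjecture removes the normal subgroups of its fusion system. Theorem \ref{odd} then reduces the problem to one inequality for blocks of quasisimple groups (cf.\ Theorem \ref{quasi}).

This paper is organised as follows. In \S\ref{s:prelim} we fix notation and recall the block theory that we need, and in \S\ref{s:bounds} we obtain some bounds for simple groups. In \S\ref{s:affine} we prove Theorem \ref{odd}, in \S\ref{s:quasi} we consider the blocks of quasisimple groups, and in \S\ref{s:proof} we prove Theorem \ref{main}. In \S\ref{s:comp} we comment on the numerical data.

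\section{Preliminaries}\label{s:prelim}

Apart from algebraic groups, all groups are finite, and all blocks are $2$-blocks. We write $O(G)$ for the largest normal subgroup of $G$ of odd order, and $A_2$ for the Sylow $2$-subgroup of an abelian group $A$. The first lemma is a form of Gallagher's inequalities \cite{Gal}.

\begin{lemma}\label{gal}
Let $G$ act on a finite set $\Omega$.
\begin{itemize}
\item[(i)] If $H\leq G$, then $\kappa(G,\Omega)\leq |G:H|\,\kappa(H,\Omega)$.
\item[(ii)] If $M\unlhd G$, then $\kappa(G,\Omega)\leq k(G/M)\,\kappa(M,\Omega)$. If $M$ acts trivially on $\Omega$, then also $\kappa(G,\Omega)\leq k(M)\,\kappa(G/M,\Omega)$.
\item[(iii)] If every element of $G$ is conjugate into one of the subgroups $H_1,\ldots,H_t$, then $\kappa(G,\Omega)\leq\sum_i\kappa(H_i,\Omega)$.
\item[(iv)] If $N\unlhd G$ and $\Omega$ is a $G$-stable subset of $\Irr(N)$, then at most $\kappa(G/N,\Omega)$ irreducible characters of $G$ lie over members of $\Omega$.
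\end{itemize}
\end{lemma}

\begin{proof}
Let $c(G):=k(G)|G|$ be the number of commuting pairs in $G$, so that $\kappa(G,\Omega)=|G|^{-1}\sum_{\omega\in\Omega}c(G_\omega)$. By \cite{Gal}, $c(G_\omega)\leq|G:H|^2c(H_\omega)$ and $c(G_\omega)\leq c(M_\omega)c(G_\omega M/M)$, and (i) and (ii) follow. Since $\kappa(G,\Omega)$ is the number of orbits of $G$ on the pairs $(\omega,g)$ with $g\in G_\omega$, (iii) holds. Lastly, at most $k(G_\theta/N)$ irreducible characters of $G$ lie over $\theta\in\Irr(N)$.
\end{proof}

\begin{lemma}\label{wreath}
Let $G$ be a group of odd order acting on $\Omega=\Omega_1\times\cdots\times\Omega_m$ and preserving this decomposition, where $|\Omega_i|\geq2$ for all $i$. If $G_0$ is the kernel of the action of $G$ on the $m$ factors, then $\kappa(G,\Omega)\leq|G_0||\Omega|$.
\end{lemma}

\begin{proof}
Let $P:=G/G_0$. If $\langle x,y\rangle\leq G$ has $j$ orbits on the factors, then it fixes at most $2^{j-m}|\Omega|$ points of $\Omega$, and exactly $2^j$ vectors of the permutation module $\mathbb{F}_2^m$. Each commuting pair in $P$ has at most $|G_0|^2$ commuting lifts, so $\kappa(G,\Omega)\leq|G_0||\Omega|2^{-m}\kappa(P,\mathbb{F}_2^m)$. Now $\kappa(P,\mathbb{F}_2^m)\leq2^m$ by \cite{Glu}.
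\end{proof}

Let $\cO$ be a sufficiently large complete discrete valuation ring of characteristic $0$ whose residue field $\Bbbk$ is algebraically closed of characteristic $2$. We refer to \cite{AKO,Lin,Nav} for blocks and fusion systems. We write $\cF_b$ for the fusion system of a block $b$ on a defect group $D$, and $\Aut(D,\cF_b)$ for the group of fusion-preserving automorphisms of $D$. Recall that an abelian strongly closed subgroup of $D$ is normal in $\cF_b$.

If $N\unlhd G$ and $b$ is a $G$-stable block of $N$, then $G[b]$ denotes the normal subgroup of $G$ whose elements act on $\cO Nb$ as inner automorphisms. It fixes every character in $b$.

\begin{lemma}\label{dade}
Let $N\unlhd G$, and let $b$ be a $G$-stable block of $N$ with maximal subpair $(D,e)$.
\begin{itemize}
\item[(i)] $|G:G[b]|_{2'}\leq|A|_{2'}$, where $A\leq\Aut(D,\cF_b)$ is the group induced by $N_G(D,e)$.
\item[(ii)] If $b$ is principal, then $G[b]$ contains every element of odd order in $C_G(D)$.
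\item[(iii)] If $G=G[b]$ and $|G:N|$ is odd, then every block $B$ of $G$ covering $b$ has fusion system $\cF_b$, and lying over gives a bijection from $\Irr(B)$ to $\Irr(b)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $E$ be the inertial quotient of $b$ and $C$ the stabiliser of $e$ in $C_G(D)$. By a theorem of Dade (cf.\ \cite[Theorem 3.13]{Mur}), there is a homomorphism $C\to\Hom(E,\Bbbk^*)$ whose kernel lies in $G[b]$. Since $G=NN_G(D,e)$, we have $|G:NC|_{2'}=|A|_{2'}/|E|$, and (i) follows. Part (ii) is Alperin's theorem \cite{Alp}, and in (iii) the two blocks are naturally Morita equivalent \cite{Kul2}.
\end{proof}

For a block $b$ of a group $L$, we define $\mu(b)$ to be the odd part of the index in $\Aut(L)_b$ of the subgroup of automorphisms that are inner on $\cO Lb$. Thus $\mu(b)\leq|\Out(L)|_{2'}$, and $\mu(b)\leq|\Aut(D,\cF_b)|_{2'}$ by Lemma \ref{dade}(i).

\begin{lemma}\label{normal}
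Let $N\unlhd G$, and let $B$ be a block of $G$ covering a $G$-stable block $b$ of $N$. If $O_2(\cF_B)=1$, then $O_2(\cF_b)=1$.
\end{lemma}

\begin{proof}
By \cite[Theorem 3.5]{KS}, $\cF_B$ is a subsystem of a saturated fusion system $\cF$ in which $\cF_b$ is weakly normal, and the defect group of $B$ contains that of $b$. By the Frattini property, $Z(O_2(\cF_b))$ is strongly closed in $\cF$, and so it is normal in $\cF_B$.
\end{proof}

\begin{lemma}\label{small}
Let $b$ be a block with defect group $D\neq1$ and $O_2(\cF_b)=1$. If $D$ has a cyclic subgroup of index $2$, or $D\simeq C_{2^a}\wr C_2$, then $k(b)\leq|D|$ and $\mu(b)=1$.
\end{lemma}

\begin{proof}
The group $D$ is dihedral, semidihedral or wreathed, since the other possibilities force $O_2(\cF_b)\neq1$. Thus $\Aut(D)$ is a $2$-group, and $k(b)\leq|D|$ by results of Brauer, Olsson and K\"ulshammer (cf.\ \cite{Kul1,Sam}).
\end{proof}

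The next result is our only use of the weight conjecture.

\begin{lemma}\label{awc}
Let $B$ be a block of $G$, and let $(Q,e)$ be a $B$-subpair with $Q\unlhd\cF_B$. Then $e$ is a block of $N_G(Q,e)$ that has a defect group in common with $B$, and $k(e)=k(B)$.
\end{lemma}

\begin{proof}
The block $e$ has fusion system $N_{\cF_B}(Q)=\cF_B$. By \cite{OAI}, every block has as many irreducible Brauer characters as it has classes of weights. It follows that the number of ordinary characters in a block is determined by its fusion system and its K\"ulshammer--Puig classes $\alpha_P$, where $P$ ranges over the centric subgroups \cite[\S1]{KLLS}. If $P\geq Q$, then $B$ and $e$ have the same class $\alpha_P$, since it is defined inside the normaliser of the subpair at $P$, which lies in $N_G(Q,e)$. In general, the stabiliser of $P$ in $\Aut_{\cF_B}(PQ)$ maps onto $\Aut_{\cF_B}(P)$ with kernel a $2$-group, and $\alpha_P$ and $\alpha_{PQ}$ have the same image in its second cohomology group \cite[Theorem 8.14.5]{Lin}. Thus $\alpha_{PQ}$ determines $\alpha_P$.
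\end{proof}

\section{Bounds for simple groups}\label{s:bounds}

In this section, we collect the numerical information about simple groups that is used in \S\ref{s:affine} and \S\ref{s:quasi}. We refer to \cite{Car,GLS} for the structure of groups of Lie type.

\begin{lemma}\label{easy}
Let $S$ be a non-abelian simple group that is not isomorphic to $A_7$, $J_1$, $\PSL_2(2^f)$ or a group of Lie type in odd characteristic. Then $k(S)|\Out(S)|_{2'}\leq|S|_2$.
\end{lemma}

\begin{proof}
For the sporadic groups and the Tits group, see \cite{Atlas}. For $n\geq8$, we have $k(A_n)\leq2p(n)\leq|A_n|_2$, where $p(n)$ is the partition function. Suppose that $S$ is of Lie type in characteristic $2$. Then $k(S)\leq27.2q^\ell$ by \cite[Theorem 1.1]{FG}, where $\ell$ is the rank of the algebraic group. This suffices unless $S$ is $\PSL_4(2)$, $\Sp_4(4)$, $\Sp_4(8)$, a Suzuki group or $\PSL^\varepsilon_3(q)$. The first three have $14$, $27$ and $83$ classes, and $k({}^2B_2(q))=q+3$, so the inequality holds for these. For $S=\PSL_3^\varepsilon(q)$ with $q\geq4$, we have $(3,q-\varepsilon)k(S)\leq q^2+q+12$, and so $k(S)|\Out(S)|_{2'}\leq\frac12q(q^2+q+12)\leq q^3$.
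\end{proof}

For the rest of this section, $\bG$ is a simple algebraic group in odd characteristic with Weyl group $W$, and $F$ is a Frobenius map for an $\mathbb{F}_q$-structure that acts on $W$ as the graph automorphism $\gamma$. Let $S$ be the associated simple group, and let $d$ be the $2$-part of its index in the adjoint group. Let $e\in\{1,2\}$ be the order of $q$ modulo $4$, and define $a\geq2$ by $2^{a+1}=(q^2-1)_2$. The classes of $F$-stable maximal tori correspond to the $W$-classes of elements $w\in W\gamma$, and we write $T_w$ for the finite tori. Define
$$\eta:=\frac{1}{|\bG^F|_2}\sum_w o(w^2)\,|T_w|_2,$$
where $w$ ranges over class representatives and $o(\cdot)$ denotes order. This does not depend on the isogeny type.

\begin{lemma}\label{eta}
If $\gamma^2=1$, then $\eta$ is bounded as in Table $\ref{tab}$. In particular, $\eta\leq1$, and $\eta<1/6$ when $S=\POm_8^+(q)$.
\end{lemma}

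\begin{table}[!ht]
\renewcommand{\arraystretch}{1.35}
\centering
\begin{tabular}{lll}
\hline
Type & Small rank & Otherwise\\
\hline
$A^\varepsilon_{n-1}$, $q\equiv\varepsilon\ (4)$ & $\frac34,\frac{27}{32}$ for $n=2,3$ & $3/(n!)_2$\\
$A^\varepsilon_{n-1}$, $q\equiv-\varepsilon\ (4)$ & $\frac34,\frac{15}{16},\frac{156}{512},\frac{370}{1024},\frac{1568}{8192},\frac{3806}{16384}$ for $n=2,\ldots,7$ & $16/(n!)_2$\\
$B_n$, $C_n$ & $\frac{40}{128},\frac{210}{1024}$ for $n=2,3$ & $9/(2^n(n!)_2)$\\
$D_n$, ${}^2D_n$ & $\frac{796}{16384}$ for $D_4$, $\frac{392}{2048}$ for ${}^2D_4$ & $72/(2^nd\,((n-1)!)_2)$\\
$G_2$, $F_4$, $E_6^\varepsilon$, $E_7$, $E_8$ & $\frac{42}{64},\frac{73}{128},\frac{109}{128},\frac{444}{1024},\frac{834}{16384}$ & \\
\hline
\end{tabular}
\caption{Upper bounds for $\eta$}
\label{tab}
\end{table}

\begin{proof}
The $2$-part of $\Phi_i(q)$ is $2^a$ if $i=e$, is $2$ if $i$ is any other power of $2$, and is $1$ otherwise. Thus each term of $\eta$ depends only on $a$ and $e$ and is largest when $a=2$, which we now assume.

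In type $A$, we work in $\GL_n^\varepsilon(q)$. Give an $i$-cycle the weight $u_i:=(q^i-\varepsilon^i)_2\,i/(2,i)$. This is $4i_2\,i/(2,i)$, unless $i$ is odd and $q\equiv-\varepsilon\pmod4$, in which case it is $2i$. The sum in $\eta$ is at most the coefficient of $x^n$ in $\prod_i(1-u_ix^i)^{-1}$, and this gives the entries for small rank. If $q\equiv\varepsilon\pmod4$, then $u_1=4$, and the product over $i\neq1$ is less than $3$ at $x=1/4$. Hence the coefficient is at most $3\cdot4^n$, while $|\GL_n^\varepsilon(q)|_2=4^n(n!)_2$. Otherwise $u_2=8$, the product over $i\neq2$ is less than $11$ at $x=8^{-1/2}$, and $|\GL_n^\varepsilon(q)|_2\geq8^{n/2}(n!)_2/\sqrt2$.

In types $B$, $C$ and $D$, we may replace $q$ by $-q$, so we assume that $q\equiv1\pmod4$. Positive $i$-cycles have weight $4i_2\,i/(2,i)$ and negative $i$-cycles have weight $2i$. The corresponding product, omitting positive $1$-cycles, is less than $9$ at $x=1/4$, and $|\Sp_{2n}(q)|_2=4^n2^n(n!)_2$. In type $D_n$, we have $d=4$ and $|\bG^F|_2=|\Sp_{2n}(q)|_2/2$, and a signed cycle type gives at most $(2,n)$ classes. In type ${}^2D_n$, we have $d=2$ and $|\bG^F|_2=|\Sp_{2n}(q)|_2/(4n_2)$, and no class splits. The entries follow.

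The tori of $G_2(q)$ have $2$-parts $16,4,4,4,1,1$, and $o(w^2)=3$ for the last two. In types $F_4$, $E_6^\varepsilon$, $E_7$ and $E_8$, there are $25$, $25$, $60$ and $112$ classes, and $o(w^2)$ is at most $6$, $9$, $15$ and $15$. One class, for which $w^2=1$, has $|T_w|_2/|\bG^F|_2$ equal to $2^{-7}$, $2^{-7}$, $2^{-10}$ and $2^{-14}$ respectively, and every other class has at most half of this value.
\end{proof}

Now let $\bG$ be simply connected, with dual $\bG^*$. For a semisimple element $s\in\bG^{*F}$ of odd order, $\cE_2(\bG^F,s)$ is the union of the Lusztig series $\cE(\bG^F,st)$, where $t$ ranges over the $2$-elements centralising $s$. It is a union of blocks (cf.\ \cite[Theorem 9.12]{CE}). Define
$$\rho(S):=|\Irr(S)\cap\cE_2(\bG^F,1)|\,/\,|S|_2.$$
In particular, the principal block of $S$ has at most $\rho(S)|S|_2$ characters.

\begin{lemma}\label{rho}
If $S$ has non-abelian Sylow $2$-subgroups, then $\rho(S)\leq2/3$. Moreover, $\rho(S)\leq1/2$ if $S=\PSL_3^\varepsilon(q)$, and $\rho(S)\leq1/3$ if $S$ is $\POm_8^+(q)$, or $\PSp_4(q)$ with $a=2$.
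\end{lemma}

\begin{proof}
The characters in question are those in $\cE(\bG^F,t)$, where $t$ is a $2$-element of the socle $S^*$ of $\bG^{*F}$. Let $\bC:=C^\circ_{\bG^*}(t)$ and $A:=C_{\bG^*}(t)^F/\bC^F$, so that $|A|\leq d$. Let $\mathcal U$ be the set of unipotent characters of $\bC^F$, let $\mathcal T$ be the set of classes of $F$-stable maximal tori of $\bC$, and let $\delta_t:=|\mathcal U|-|\mathcal T|$. By Jordan decomposition \cite{Lus}, $|\cE(\bG^F,t)|\leq d|\mathcal U/A|$. The unipotent Deligne--Lusztig characters of $\bC^F$ are linearly independent and are permuted by $A$ in the same way as $\mathcal T$, so $|\mathcal U/A|\leq|\mathcal T/A|+\delta_t$.

The sum of the $|\mathcal T/A|$ over the classes of $t$ is the number $\nu$ of classes of pairs $(\bT,t)$, where $\bT$ is an $F$-stable maximal torus and $t$ is a $2$-element of $\bT\cap S^*$. Hence
\begin{equation}\label{e1}
\rho(S)|S|_2\leq d\nu+d\sum_t\delta_t,\qquad\text{and}\qquad d\nu\leq\sum_w|T_w|_2.
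\end{equation}
If $\beta$ is an upper bound for the ratios $|\mathcal U|/|\mathcal T|$, then $\delta_t\leq(\beta-1)d|\mathcal T/A|$, and so
\begin{equation}\label{e2}
\rho(S)\leq d\,(1+d(\beta-1))\,\frac{\sum_w|T_w|_2}{|\bG^F|_2}\leq d\,(1+d(\beta-1))\,\eta.
\end{equation}
The ratio $|\mathcal U|/|\mathcal T|$ is multiplicative over the simple factors of $\bC^F$. By \cite[\S13]{Car}, it is $1$ in type $A$; it is $14/13$ for $D_4$ and $10/9$ for ${}^2D_4$; it is at most $6/5$ for $B_m$ and $C_m$ with $m\leq3$, and for $D_m$ and ${}^2D_m$ with $m\leq7$; it is at most $3/2$ in rank at most $8$, except for $G_2$; and it is at most $1+\sqrt m$ for a classical factor of rank $m$. At most two factors are not of type $A$, and there is at most one such factor in type $B_3$ or $C_3$, or in type $D_n$ or ${}^2D_n$ with $n\leq7$.

Now (\ref{e2}) and Table \ref{tab} prove the lemma in types $B_n$ and $C_n$ for $n\geq3$, in types $D_n$ and ${}^2D_n$, and in type $A_{n-1}^\varepsilon$ (where $d\leq n_2$, and $d\leq2$ if $q\equiv-\varepsilon\pmod 4$) when $n\geq5$, or $n=4$ and $q\equiv-\varepsilon\pmod4$. In types $F_4$, $E^\varepsilon_6$, $E_7$ and $E_8$, we use the first inequality in (\ref{e2}), where the quotient is at most $25/2^7$, $25/2^7$, $60/2^{10}$ and $112/2^{14}$.

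In types $B_2$, $G_2$ and ${}^3D_4$, only $t=1$ has $\delta_t\neq0$, and $\delta_1$ is $1$, $4$ and $1$. Thus (\ref{e1}) gives $\rho(S)\leq42/64$. If $S=\PSp_4(q)$ and $a=2$, then there are five classes of $t$, contributing $6$, $5$, $4$, $2$ and $2$ characters, so $\rho(S)=19/64$.

If $S=\PSL_2(q)$, then the principal block has dihedral defect groups and $\frac14|S|_2+3$ characters, so $\rho(S)\leq5/8$. If $S=\PSL^\varepsilon_3(q)$, then $d=1$. Either $q\equiv-\varepsilon\pmod4$, in which case $\nu=2^a+4$ and $|S|_2=2^{a+2}$, or $\nu=(4^a+12\cdot2^a+8)/6$ and $|S|_2=2^{2a+1}$.

Lastly, let $S=\PSL_4^\varepsilon(q)$ with $q\equiv\varepsilon\pmod4$. The Sylow $2$-subgroup of $T_w\cap S^*$ for the torus of order $(q-\varepsilon)^3$ has order $2^{3a-2}$, and an element of order $3$ in $W$ fixes $2^{a-2}$ of its elements. Hence this torus contributes at most $\frac38\cdot2^{3a}$ to $d\nu$. The other four contribute at most $(\frac12+\frac14+\frac1{16}+\frac1{16})2^{3a}$. Since $|S|_2=2^{3a+1}$, we obtain $\rho(S)\leq5/8$.
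\end{proof}

We finish this section with two observations on automorphisms of odd order.

\begin{lemma}\label{aut}
Let $P$ be a non-abelian Sylow $2$-subgroup of $S$.
\begin{itemize}
\item[(i)] Every diagonal or field automorphism of odd order in $\Out(S)$ has a representative that centralises $P$. If $S\neq\POm_8^+(q)$, then this holds for every element of odd order in $\Out(S)$.
\item[(ii)] Suppose that the Schur multiplier of $S$ has cyclic Sylow $2$-subgroups, and that $S$ is not $\PSp_{2m}(q)$ with $m\geq3$. Then $|\Aut(P,\cF_P(S))|_{2'}$ is $3$ if $S=\PSp_4(q)$ with $a=2$, and is $1$ otherwise.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The fixed subgroup of a field automorphism of odd order has odd index in $S$, as does the subgroup $G_2(q_1)$ fixed by a generator of the odd part of $\Out({}^3D_4(q))$. A Sylow $2$-subgroup of $\GL_n^\varepsilon(q)$ preserves a direct summand of $2$-power dimension, and the scalars on this summand induce all diagonal automorphisms of odd order. In type $E_6^\varepsilon$, we use the centre of a Levi subgroup of type $D_5$, which has odd index.

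(ii) By \cite[Theorem B]{BMO}, there is a simple group $S_1$ of Lie type in odd characteristic that has the same $2$-fusion system as $S$, and whose automorphisms induce all of $\Aut(P,\cF_P(S))$. The fusion system determines $H^2(S,\mathbb{F}_2)$, so $S_1\neq\POm_8^+(q_1)$. By (i), the number in question is $|N_S(P):PC_S(P)|$, and this is given by \cite{Kon}.
\end{proof}

\section{Affine groups}\label{s:affine}

Let $X$ be a group with a non-abelian simple normal subgroup $S$. By a \emph{normal covering} of $X$, we mean a list of proper subgroups $H_1,\ldots,H_t$ for which $X=SH_i$ for all $i$ and every element of $X$ is conjugate into some $H_i$. Its \emph{weight} is $\sum_i|H_i|_2/|X|_2$. If $S\leq X_0\leq X$, then the $H_i\cap X_0$ form a normal covering of $X_0$ with the same weight. In this section, we prove the following result and deduce Theorem \ref{odd}.

\begin{prop}\label{cover}
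Let $X$ be an almost simple group with socle $S$ where $|X:S|$ is odd. Then one of the following holds.
\begin{itemize}
\item[(i)] $k(S)|\Out(S)|_{2'}\leq|S|_2$.
\item[(ii)] $X$ has a normal covering of weight at most $1$.
\item[(iii)] $X$ has a normal subgroup of index $3$ with a normal covering of weight at most $1/6$.
\end{itemize}
\end{prop}

Throughout this section, $\bG$ is an adjoint simple algebraic group and $F$ is a Steinberg map. We regard $\bG$ and its graph and field automorphisms as lying in one abstract group. Thus an automorphism $x$ of $S$ is induced by an element $\tilde x$ of this group that commutes with $F$.

\subsection{The generic case}

\begin{lemma}\label{generic}
Suppose that $q$ is odd and $F=\gamma\phi^m$, where $\gamma^2=1$, $m$ is odd and $\phi$ is a split Frobenius map commuting with $\gamma$. Then $\widetilde X:=\bG^F\langle\gamma\phi\rangle/\langle F\rangle$ has a normal covering of weight at most $\eta$.
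\end{lemma}

\begin{proof}
Let $\bT$ be the standard maximal torus. For each class representative $w\in W\gamma$, choose a lift $\dot w\in N_\bG(\bT)^\phi\gamma$, and a cocharacter $\lambda$ of $\bT$ fixed by $w$ that is orthogonal to as few roots as possible. Let $\bR_w$ be the connected soluble group generated by $\bT$ and the root subgroups that are positive on $\lambda$. It is normalised by $\dot w$ and $\phi$.

Let $i$ be odd, let $\sigma\in\bG\gamma\phi^i$, and let $y\in\bG^\sigma$. We claim that, after conjugating by an element of $\bG$, we have $\sigma=\dot w\phi^i$ and $y\in\bR_w$ for some $w$. Let $\bC$ be the connected centraliser of the semisimple part of $y$. Then $y$ lies in a $\sigma$-stable Borel subgroup $\bB$ of $\bC$. By the Lang--Steinberg theorem, we may assume that $\bT\leq\bB$ and $\sigma=\dot w\phi^i$. The sum of the positive coroots of $\bB$ is fixed by $w$ and is orthogonal to no root of $\bC$, so the same is true of $\lambda$. Hence $\bR_w$ contains a $\sigma$-stable Borel subgroup of $\bC$, and this is $\bC^\sigma$-conjugate to $\bB$. The claim follows.

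Let $x\in\widetilde X$. Replacing $x$ by another generator of $\langle x\rangle$, we may assume that $x$ is the image of some $\sigma\in\bG^F\gamma\phi^i$, where $m=in$. Then $y:=\sigma^nF^{-1}$ lies in $\bG^\sigma$. Conjugating as in the claim takes $F=y^{-1}\sigma^n$ into the coset $\bR_w\dot w^n\phi^m$. This coset depends only on $w$ and on the odd integer $n$ modulo $o(w)$, so there are $o(w^2)$ possibilities for each $w$. Fix an element $F'=\dot w^{n'}\phi^m$ in each, with $n'$ odd. By the Lang--Steinberg theorem in $\bR_w$, we may conjugate further so that $F=F'$ and $\sigma\in\bR_w\dot w\phi^i$. Then $x$ lies in
$$\Sigma:=R\,\langle\dot w\phi,\phi^2\rangle/\langle F'\rangle,\qquad\text{where }R:=\bR_w^{F'}.$$
Each such $\Sigma$ determines a conjugacy class of soluble subgroups of $\widetilde X$, and $\widetilde X=S\Sigma$.

The group $\Sigma/R$ is abelian, and $x^n\in R$. Thus $x$ lies in the preimage $\Sigma_1$ of the odd part of $\Sigma/R$. Write $\Sigma_1/O(R)=Q\rtimes U$, where $Q=\bT^{F'}_2$ and $|U|$ is odd. Since $\phi$ acts on $Q$ as a scalar, which has $2$-power order, both $U$ and $\langle x\rangle$ induce on $Q$ the odd part of $\langle w\rangle$. Hence $x$ is conjugate into the preimage $H$ of $C_Q(U)\times U$, and
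$$|H|_2=|C_Q(x)|\leq|\bT^{w\phi^i}|_2=|T_w|_2,$$
where the last equality holds because $i$ and $m$ are odd. Lastly, $U$ centralises the diagonal automorphisms of $2$-power order in $\Out(S)$, so $[Q,U]$ is covered by $S$. Thus $SH=\widetilde X$, and the subgroups $H$ form the required covering.
\end{proof}

\subsection{The remaining groups}

\begin{lemma}\label{pair}
Let $x\in\Aut(S)$, and let $\bP$ be minimal among the parabolic subgroups of $\bG$ normalised by $\tilde x$ and $F$. Then $\bL:=\bP/R_u(\bP)$ has a maximal torus that is normalised by $\tilde x$ and $F$ and contains the image of $\langle x\rangle\cap\bG^F$.
\end{lemma}

\begin{proof}
We may write $\langle\tilde x,F\rangle=\langle\sigma\rangle\times\langle y\rangle$, where $\sigma$ is a Steinberg map and $y$ is an algebraic automorphism of finite order. By the Borel--Tits theorem and the minimality of $\bP$, the group $C^\circ_\bL(y)$ is reductive. Let $\bS$ be a $\sigma$-stable maximal torus of it. Then $y$ has finitely many fixed points on the derived subgroup of $C_\bL(\bS)$, so this subgroup is trivial by \cite[10.12]{Ste}. Thus $C_\bL(\bS)$ is a maximal torus with the required properties.
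\end{proof}

\begin{proof}[Proof of Proposition $\ref{cover}$]
By Lemma \ref{easy}, we may assume that $S$ is $A_7$, $J_1$, $\PSL_2(2^f)$ or of Lie type in odd characteristic. For $A_7$, take the subgroups $C_4$, $C_5$, $C_6$ and $7{:}3$. For $J_1$, take cyclic subgroups of orders $6$, $7$, $10$, $11$, $15$ and $19$. Both coverings have weight $1$.

Let $S=\PSL_2(2^f)$, so that $X=S\langle\psi\rangle$ for a field automorphism $\psi$ of odd order. An element of even order is conjugate into $\langle t\rangle\times\langle\psi\rangle$, where $t\in\SL_2(2)$ is an involution. By Lemma \ref{pair}, an element of odd order is conjugate into a Hall $2'$-subgroup of one of the two torus normalisers. The weight is $4/2^f\leq1$.

Now suppose that the characteristic is odd. If $S$ is not $\POm_8^+(q)$, ${}^2G_2(q)$ or ${}^3D_4(q)$, then $X$ lies in a group $\widetilde X$ as in Lemma \ref{generic}, so (ii) holds by Lemma \ref{eta}. If $S=\POm_8^+(q)$, then a normal subgroup of $X$ of index $1$ or $3$ lies in $\widetilde X$, so (ii) or (iii) holds.

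Lastly, let $S$ be ${}^2G_2(q)$ or ${}^3D_4(q)$. Let $x\in X$, and let $\bP$ and $\bT\leq\bL$ be as in Lemma \ref{pair}. The stabiliser $N$ of $(\bP,\bT)$ in $X$ is soluble and $X=SN$. Moreover, $x$ has odd order modulo the preimage $R$ of $\bT^F$ in $\bP^F$. Thus $x$ is conjugate into the preimage $H$ of a Hall $2'$-subgroup of $N/R$, and $|H|_2=|\bT^F|_2$. The pairs for which $\bT$ lies in no proper $F$-stable parabolic subgroup of $\bL$ give one such $H$ for each class of maximal tori of $\bG$. The sum of the $|H|_2$ is $2+4+1+1=|S|_2$ for ${}^2G_2(q)$, and it is $(2^a+2)^2+3$ for ${}^3D_4(q)$.

Consider any other pair. If $\bT$ has split rank $1$ modulo $Z(\bL)$, then $x$ normalises both minimal $F$-stable parabolic subgroups of $\bL$ that contain $\bT$, contrary to the choice of $\bP$. Hence $S={}^3D_4(q)$, $\bP=\bG$ and $\bT$ is maximally split. As $x$ normalises no $F$-stable Borel subgroup, it acts on the split part of $\bT$ as a scalar multiple of a rotation of order $3$. Thus $x$ centralises no involution of $\bT^F$, so $x$ has odd order. We therefore add a Hall $2'$-subgroup of $N$ to the covering, and $(2^a+2)^2+4\leq2^{2a+2}=|S|_2$.
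\end{proof}

\subsection{Proof of Theorem \ref{odd}}

Let $\kappa_0$ be the maximum of $\kappa(H,\Omega)$ over the subgroups $H$ of odd order. By induction, $\kappa(H,\Omega)\leq|H|_2\kappa_0$ for every proper subgroup $H$ of $G$. By Lemma \ref{gal}(i), we may assume that $G$ has no proper subgroup of $2$-power index. Let $K$ be the last term of the derived series of $G$. Then $|G:K|$ is odd by Hall's theorem, so we may assume that $K\neq1$.

Let $K/M\simeq S^m$ be a chief factor of $G$, and let $C$ be its centraliser in $G$. Then $G/C$ embeds in $X\wr S_m$, where $X$ is the group induced on one factor $S$ by its normaliser. The index $|X:S|$ is odd, so Proposition \ref{cover} applies.

In case (i), Lemmas \ref{gal}(iv) and \ref{wreath} give
$$k(G/C)\leq\kappa(G/KC,\Irr(S)^m)\leq(k(S)|\Out(S)|_{2'})^m\leq|G:C|_2,$$
and we are done by Lemma \ref{gal}(ii).

In case (ii), let $\Delta$ be the disjoint union of the coset spaces of the subgroups in the covering, and let $\xi$ be the weight. Every element of $X$ fixes a point of $\Delta$, so every element of $G$ fixes a point of $\Delta^m$ in the product action. The point stabilisers are proper subgroups of $G$. By Lemma \ref{gal}(iii),
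$$\kappa(G,\Omega)\leq|G|_2\kappa_0\sum_\Gamma\frac1{|\Gamma|_2},$$
where $\Gamma$ ranges over the orbits of $G$ on $\Delta^m$. Each $\Gamma$ is a union of $S^m$-orbits of equal length, so this sum is at most the corresponding sum for $S^m$, which is $\xi^m\leq1$.

In case (iii), let $X_0$ be the subgroup of index $3$, and let $G_1$ be the preimage of $X_0^m$ in $G$. A permutation group of odd order and degree $m$ has order at most $3^{(m-1)/2}$ \cite{Dix}, so $|G:G_1|\leq(3\sqrt3)^m$. Applying the argument of case (ii) to $G_1$ and using Lemma \ref{gal}(i), we obtain $\kappa(G,\Omega)\leq(3\sqrt3/6)^m|G|_2\kappa_0\leq|G|_2\kappa_0$. \hfill$\Box$

\section{Quasisimple groups}\label{s:quasi}

In this section, we prove the following theorem.

\begin{thm}\label{quasi}
Let $L$ be a quasisimple group whose centre has odd order, and let $b$ be a block of $L$ with defect group $D\neq1$. If $O_2(\cF_b)=1$, then $k(b)\mu(b)\leq|D|$.
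\end{thm}

Note that $D$ is non-abelian. Until \S\ref{s:qproof}, we assume that $L=\bG^F/Z$, where $\bG$ is simple and simply connected in odd characteristic, $F$ is a Frobenius map, and $Z$ is the Sylow $2$-subgroup of $Z(\bG^F)$. The block of $\bG^F$ dominating $b$ lies in $\cE_2(\bG^F,s)$ for some $s$ of odd order. Let $\bM^*$ be the smallest Levi subgroup of $\bG^*$ containing $C^\circ_{\bG^*}(s)$, and let $\bM\leq\bG$ be dual to it.

The component group of $C_{\bG^*}(s)$ is cyclic of odd order, and it is trivial unless $\bG$ has type $A$ or $E_6$. By the theorem of Bonnaf\'e, Dat and Rouquier \cite[Theorem 7.7]{BDR}, there is a group $\bN^F$ between $\bM^F$ and its normaliser, with $|\bN^F:\bM^F|$ dividing the order of this component group, for which the following holds. The block $b$ is Morita equivalent to a block $c$ of $\bN^F/Z$ with the same defect group and fusion system, and $c$ covers an $\bN^F$-stable block $c_0$ of $\bM^F/Z$ in the series of $s$.

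Now $O_2(\cF_{c_0})=1$ by Lemma \ref{normal}, so
\begin{equation}\label{e3}
Z(\bM)^F_2=Z.
\end{equation}
A one-dimensional torus has an even number of rational points. Hence (\ref{e3}) implies that if $\bM\neq\bG$ and $\bM$ has a factor of exceptional type, then $[\bM,\bM]$ has type $E_6$.

\subsection{The case where $C^\circ_{\bG^*}(s)$ is a Levi subgroup}\label{s:levi}

Here $c_0$ comes from a unipotent block of $\bM^F$ by tensoring with a linear character. By \cite[Theorem 21.14]{CE} and \cite{Eng}, a non-principal unipotent block of $\bM^F$ exists only if $\bM$ has a factor of exceptional type. Given (\ref{e3}), such a block has central defect unless $\bM=\bG$ has type $E_7$ or $E_8$.

\begin{lemma}\label{unip}
Theorem $\ref{quasi}$ holds if $s=1$.
\end{lemma}

\begin{proof}
If $b$ is principal, then $\mu(b)=1$ by Lemmas \ref{dade}(ii) and \ref{aut}(i), unless $L=\POm_8^+(q)$, in which case $\mu(b)\leq3$. The result follows from Lemma \ref{rho}.

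Otherwise, by \cite{Eng}, $\bG$ has type $E_7$ or $E_8$, and $b$ is one of two complex conjugate blocks. These are labelled by a Levi subgroup $\bL$ of type $E_6$ and the characters $E_6[\theta^{\pm1}]$ or ${}^2E_6[\theta^{\pm1}]$. A defect group in $\bG^F$ is an extension of $A:=Z(\bL)^F_2$ by a Sylow $2$-subgroup of the relative Weyl group, which has type $A_1$ or $G_2$ respectively. In type $E_7$, the group $A$ is cyclic, and Lemma \ref{small} applies.

In type $E_8$, we have $A\simeq C_{2^a}\times C_{2^a}$, and $D/A$ is generated by inversion and the interchange of coordinates. Thus $|D|=2^{2a+2}$, and $A=C_D(D')$ is characteristic. An automorphism of $D$ of odd order normalises the image of $D$ in $\Aut(\Omega_1(A))\simeq S_3$, which has order $2$. Hence it centralises $A$, and so it is trivial. Thus $\mu(b)=1$.

By \cite[Th\'eor\`eme B]{Eng}, a character in $\cE(\bG^F,t)$ lies in the principal block if its Jordan correspondent does. Hence if $t\neq1$ and $\cE(\bG^F,t)$ meets $b$, then $C_{\bG^*}(t)$ has semisimple type $E_6$, $E_6A_1$, $E_7$ or $E_7A_1$. Accordingly, $C_{\bG^*}(t)^F$ has $2$, $4$, $4$ or $8$ unipotent characters outside its principal block. This is twice the number of classes of $F$-stable Levi subgroups of type $E_6$ in $C_{\bG^*}(t)$. In $\bG^*$ there are six classes of these Levi subgroups, and their centres have the orders of the maximal tori of $G_2(q)$. Counting pairs consisting of such a Levi subgroup and a non-trivial central $2$-element, we find that each of the two blocks has at most $(2^a+2)^2-4$ non-unipotent characters. Each has fewer than $32$ unipotent characters by \cite{Eng}, so $k(b)\leq(2^a+2)^2+27\leq|D|$.
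\end{proof}

\begin{lemma}\label{levi}
Theorem $\ref{quasi}$ holds if $s\neq1$ and $C^\circ_{\bG^*}(s)=\bM^*$.
\end{lemma}

\begin{proof}
Since $\bM\neq\bG$ and $D\neq1$, the block $c_0$ has the same fusion system $\cF_0$ and the same number of characters as the principal block of $\overline M:=\bM^F/Z(\bM)^F$. Let $S_1,\ldots,S_n$ be the groups of Lie type associated with the $F$-orbits on the simple factors of $\bM$. Then $\overline M$ lies between $\prod S_i$ and the product of the adjoint groups. Each $D_i:=D\cap S_i$ is strongly closed in $\cF_0$, so $D_i$ is non-abelian and $S_i$ is simple. By Lemmas \ref{aut}(i), \ref{dade} and \ref{gal}(iv),
\begin{equation}\label{e4}
k(c_0)\leq|D|\prod_i\rho(S_i).
\end{equation}

We record some consequences of (\ref{e3}).

(a) \emph{We have $n\leq4$, and $n\leq2$ if $\bG$ has type $A$, $B$ or $E_6$.} This is clear for the first bound in exceptional types. In type $E_6$, no factor has type $A_1$, as $Z=1$, so $n\leq2$. Suppose that $\bG$ is classical, and let $j$ be the number of $F$-orbits on the general linear factors of $\bM$. In type $A$, the group $Z(\bM)^F$ has $2$-rank at least $j-1$, so $j\leq2$. In the other types, $2^j$ divides $|Z^\circ(\bM)^F|$, so $j\leq2$, and $j\leq1$ in type $B$. The remaining classical factor contributes at most two of the $S_i$, and at most one in type $B$.

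(b) \emph{No $S_i$ is $\PSp_{2m}(q)$ with $m\geq3$, and $\PSp_4(q)$ occurs at most once, and only if $\bG$ has type $B$.} Indeed, in types $C$ and $F_4$, the central involution of such a factor is not central in $\bG$.

(c) \emph{The group $Z([\bM,\bM])^F_2$ is cyclic.} It lies in $Z$, so otherwise $\bG$ has type $D$ and some $F$-orbit of factors has a central involution acting as $-1$ on the natural module. This forces $n=1$ and $S_1$ to have type $A$, a contradiction.

By (c), the group $D/\prod D_i$ is cyclic, and Lemma \ref{aut}(ii) applies to each $S_i$. The systems $\cF_{D_i}(S_i)$ are simple \cite{OR}, so they are the components of $\cF_0$ and are permuted by $\Aut(D,\cF_0)$. An automorphism of odd order that centralises every $D_i$ also centralises $D/\prod D_i$, and so is trivial. Hence
\begin{equation}\label{e5}
|\Aut(D,\cF_0)|_{2'}\leq(n!)_{2'}\,3^j,
\end{equation}
where now $j=1$ if some $S_i$ is $\PSp_4(q)$ with $a=2$, and $j=0$ otherwise.

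If $\bN^F\neq\bM^F$, then $\bG$ has type $A$ or $E_6$, so the right side of (\ref{e5}) is $1$ by (a) and (b), and Lemma \ref{dade} applies. In every case, then, $k(b)=k(c_0)$ and $\cF_b\simeq\cF_0$. Thus $\mu(b)$ is bounded by (\ref{e5}). If $n\leq2$, then (\ref{e4}) and Lemma \ref{rho} give $k(b)\mu(b)\leq|D|$. If $n\geq3$, then $j=0$, and $k(b)\mu(b)\leq3(2/3)^3|D|\leq|D|$.
\end{proof}

\subsection{The case where $C^\circ_{\bG^*}(s)$ is not a Levi subgroup}

Elements of odd order in classical groups have Levi subgroups as connected centralisers, so $\bG$ is exceptional. Either $\bM=\bG$, or $\bG$ has type $E_7$ or $E_8$ and $[\bM,\bM]$ has type $E_6$. In the latter case, $\bN^F=\bM^F$, and $[\bM,\bM]^F\times Z$ has odd index in $\bM^F$ by (\ref{e3}). Thus in both cases $D$ is the image of a defect group $P$ of an isolated block of $[\bM,\bM]^F$.

Let $\bH$ be the semisimple group dual to the connected centraliser of the image of $s$ in $[\bM,\bM]^*$. Its type is $A_2$ in $G_2$, $A_2^2$ in $F_4$, $A_2^3$ in $E_6$, $A_5A_2$ in $E_7$, and $A_8$, $A_4^2$ or $E_6A_2$ in $E_8$. Let $S_1,\ldots,S_n$ be the simple groups associated with the $F$-orbits on its factors.

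The isolated blocks were determined by Hiss and Shamash \cite{HS} for $G_2$, and by Kessar and Malle \cite[Theorem 1.2 and the tables for $\ell=2$]{KM} in the other types. Each is labelled by an $e$-cuspidal pair $(\bL,\lambda)$. The group $P$ has a normal subgroup $A$ that is a defect group of the block of $\lambda$, and $P/A$ is a Sylow $2$-subgroup of the relative Weyl group. Here $C^\circ_{\bL^*}(s)$ is a Levi subgroup, so $A$ is determined by \cite{BDR}, and there are two possibilities.
\begin{itemize}
\item[(I)] $\bH$ has type $E_6A_2$, and $\lambda$ corresponds to $E_6[\theta^{\pm1}]$ or ${}^2E_6[\theta^{\pm1}]$. Then $|P:A|=2$, and either $A$ is cyclic or $P\simeq C_{2^a}\wr C_2$.
\item[(II)] $C^\circ_{\bL^*}(s)$ is a torus. Then $A=\bT^F_2$, where $\bT$ is the centraliser in $\bH$ of a Sylow $\Phi_e$-torus, and $P/A$ acts on $A$ as a Sylow $2$-subgroup $U$ of $N_\bH(\bT)^F/\bT^F$. In particular, $|D|=\prod_i|S_i|_2$.
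\end{itemize}

\begin{lemma}\label{isol}
Theorem $\ref{quasi}$ holds if $C^\circ_{\bG^*}(s)\neq\bM^*$.
\end{lemma}

\begin{proof}
Lemma \ref{small} applies in case (I), and also in case (II) when $n=1$ and $S_1$ has type $A_2$. We exclude these cases.

If $C_{\bG^*}(s)^F=C^\circ_{\bG^*}(s)^F$, then Jordan decomposition shows that the number of characters of $L$ in $\cE_2(\bG^F,s)$ is $\prod_i\rho(S_i)|S_i|_2$, since isogenies of odd degree and tori of odd order do not affect the count. Otherwise, $\bG$ has type $E_6$, $n=3$, and a component group of order $3$ permutes the factors cyclically. By Lemma \ref{wreath}, the same product is then an upper bound. Thus
\begin{equation}\label{e6}
k(b)\leq|D|\prod_i\rho(S_i).
\end{equation}

Write $A=\prod A_{(i)}$ and $U=\prod U_i$ according to the factors $S_i$. We claim that $A$ is characteristic in $P$. First note that $U$ acts faithfully on the group $A^2$ of squares. Indeed, if $S_i$ has type $A^\varepsilon_m$ or $E_6^\varepsilon$ over $\mathbb{F}_{q'}$ with $q'\equiv\varepsilon\pmod4$, then $A_{(i)}^2$ contains the coroot lattice modulo $2$, on which the Weyl group is faithful. Otherwise, the relative Weyl group has type $B$ or $F_4$. In this case, $A_{(i)}^2$ contains $h_\alpha(-1)$ for each simple root $\alpha$ fixed by the symmetry of the diagram, and $h_\alpha(\sqrt{-1})h_{\alpha'}(\sqrt{-1})$ for each interchanged pair $\{\alpha,\alpha'\}$. Only the identity centralises all of these. Now if $A_1$ is an abelian normal subgroup of $P$, then $[A,A_1,A_1]=1$. An involution $u\in A_1A/A$ would satisfy $2(u-1)=-(u-1)^2=0$ on $A$, and so would centralise $A^2$. Hence $A_1\leq A$, and the claim follows.

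Next we claim that an automorphism $\alpha$ of $P$ of odd order that centralises $U$ and $P\cap Z$ is trivial. It normalises each $[A,U_i]$. Unless $S_i$ has type $A_5$, the group $C_{A_{(i)}}(U_i)$ is cyclic. Its involution is then the only central involution of $P$ in $[A,U_i]$, and so is fixed by $\alpha$. In type $A_5A_2$, the group $\Omega_1(Z(P))$ has order $8$, and $\alpha$ centralises the subgroup of index $2$ generated by $Z$ and the involution of the second factor. In all cases, $\alpha$ centralises $C_A(U)$. By Thompson's $A\times B$ lemma, $\alpha$ centralises $A$, and therefore $\alpha=1$.

By Lemma \ref{dade}(i), $\mu(b)$ is at most the odd part of the order of the group induced on $U$ by $\Aut(P)$. The group $U_i$ is $C_2$, $D_8$, $D_8\times C_2$, $D_8\wr C_2$ or $D_8\wr C_2$ when $S_i$ has type $A_2$, $A_4$, $A_5$, $A_8$ or $E_6$ respectively. If $\bH$ has type $A_8$, $A_4^2$ or $E_6A_2$, then $\Aut(U)$ is a $2$-group, so $\mu(b)=1$. In type $A_5A_2$, we have $|\Aut(U)|_{2'}=3$. If every factor has type $A_2$, then the generators of the $U_i$ are the only non-trivial $u\in U$ for which $[A,u]$ is cyclic, so they are permuted by $\Aut(P)$. In the last two cases, $\mu(b)\leq3$ and $\prod_i\rho(S_i)\leq\frac23\cdot\frac12$ by Lemma \ref{rho}. The result follows from (\ref{e6}).
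\end{proof}

\subsection{Proof of Theorem \ref{quasi}}\label{s:qproof}

Let $S:=L/Z(L)$. Suppose that $S$ is alternating, sporadic or the Tits group, or that $L$ is an exceptional covering group of $G_2(3)$, $\Omega_7(3)$ or $\mathrm{PSU}_4(3)$. Then $\Out(S)$ is a $2$-group, so $\mu(b)=1$, and $k(b)\leq|D|$ by \cite[\S2]{Mal}, where the case of alternating groups is due to Olsson.

Next suppose that $S$ is of Lie type in odd characteristic. Since $D$ is non-abelian, $S\neq{}^2G_2(q)$. Thus we may regard $b$ as a block of $\bG^F/Z$, and we are done by Lemmas \ref{unip}, \ref{levi} and \ref{isol}.

Lastly, suppose that $S$ is of Lie type in characteristic $2$. Then $D$ is a Sylow $2$-subgroup of $L$ by Humphreys' theorem (cf.\ \cite[\S3]{Mal}), so $S\neq\PSL_2(2^f)$. The characters in $b$ lie over a single character of $Z(L)$, so $k(b)\leq k(S)$, and Lemma \ref{easy} applies. \hfill$\Box$

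\section{Proof of Theorem \ref{main}}\label{s:proof}

Let $B$ be a block of $G$ with defect group $D$ for which $k(B)>|D|$. Choose $B$ with $|D|$ minimal, and subject to this with $|G:Z(G)|$ minimal. By the Fong--Reynolds theorem, $B$ covers a unique block of each normal subgroup of $G$.

\emph{Step 1: $O_2(G)=1$.} Suppose that $V\neq1$ is an elementary abelian normal $2$-subgroup of $G$. Let $C:=C_G(V)$, and let $c$ be the block of $C$ covered by $B$. Then $B$ is the only block covering $c$, so $|D|=|D\cap C||G:C|_2$ (cf.\ \cite[Chapter 9]{Nav}). The block $c$ dominates a unique block $\bar c$ of $C/V$, with defect group $(D\cap C)/V$. By minimality, $k(\bar c)\leq|D\cap C|/|V|$.

By Brauer's second main theorem, the span of $\Irr(c)$ has a basis indexed by the classes of pairs $(u,\varphi)$, where $u$ is a $2$-element of $C$ and $\varphi$ is an irreducible Brauer character of $C_C(u)$ in a block inducing to $c$. Translation by $V$ permutes this basis. In a permutation module for $V$, no linear character has larger multiplicity than the trivial one. Hence at most $k(\bar c)$ characters of $c$ lie over any given $\lambda\in\Irr(V)$ (cf.\ \cite[Theorem C]{Nav2}). By the Clifford correspondence, Lemma \ref{gal} and Corollary \ref{kgv},
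$$k(B)\leq\sum_\lambda k(\bar c)\,k(G_\lambda/C)=k(\bar c)\,\kappa(G/C,\Irr(V))\leq k(\bar c)|G:C|_2|V|\leq|D|,$$
where $\lambda$ ranges over orbit representatives. This is a contradiction.

\emph{Step 2: $O_2(\cF_B)=1$.} Otherwise, Step 1 and Lemma \ref{awc} give a counterexample with defect group $D$ in a proper subgroup containing $Z(G)$.

\emph{Step 3: the components.} If $B$ covers a block of defect zero of a normal subgroup $M\geq Z(G)$, then $B$ is Morita equivalent to a block of a central extension of $G/M$ with defect group isomorphic to $D$, by the theorem of Fong and Dade (cf.\ \cite[Theorem 6.8.13]{Lin}). Thus $M=Z(G)$. It follows that $N:=F^*(G)=Z(G)L_1\cdots L_m$, where $|Z(G)|$ is odd, $m\geq1$, and $B$ lies over a block $b_i$ of the component $L_i$ with defect group $D_i\neq1$. Let $b$ be the block of $N$ covered by $B$. Its defect group is $D\cap N=\prod D_i$, and we may identify $\Omega:=\Irr(b)$ with $\prod\Irr(b_i)$. By Step 2 and Lemma \ref{normal}, $O_2(\cF_{b_i})=1$, so Theorem \ref{quasi} gives
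\begin{equation}\label{e7}
k(b_i)\mu(b_i)\leq|D_i|\qquad\text{for }1\leq i\leq m.
\end{equation}

\emph{Step 4: $|D|=|D\cap N||G:N|_2$.} Let $G_0$ be the kernel of the action of $G$ on its components. Then $G_0/N$ embeds in $\prod\Out(L_i)$, so it is soluble. A stable block is covered by a unique block in an extension of $2$-power index, and the defect group grows by this index. Applying this along a chief series, we obtain $|D\cap G_0|=|D\cap N||G_0:N|_2$. Since $D_i\not\leq Z(G)$, we have $C_G(D\cap G_0)\leq G_0$. Hence $B$ is the only block covering the block of $G_0$ below it, and $DG_0/G_0$ is a Sylow $2$-subgroup of $G/G_0$ \cite[Theorems 9.17 and 9.19, Lemma 9.20]{Nav}.

\emph{Step 5: the contradiction.} Let $I$ be the normal subgroup of $G$ consisting of the elements of $G_0$ that act as inner automorphisms on every $\cO L_ib_i$, and let $J/N:=O(I/N)$. By Lemma \ref{dade}(iii), we may identify $\Omega$, as a $G$-set, with the set of characters in the block of $J$ covered by $B$. The group $I/J$ is soluble and $O(I/J)=1$, so $k(I/J)\leq|I:N|_2$ by \cite{Nag,Glu}. Since $I$ acts trivially on $\Omega$, Lemma \ref{gal} and Theorem \ref{odd} give
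$$k(B)\leq\kappa(G/J,\Omega)\leq|I:N|_2\,\kappa(G/I,\Omega)\leq|G:N|_2\,\kappa(H,\Omega)$$
for some subgroup $H$ of $G/I$ of odd order. The subgroup $H\cap G_0/I$ has order at most $\prod\mu(b_i)$, and $k(b_i)\geq2$ for all $i$. By Lemma \ref{wreath} and (\ref{e7}),
$$\kappa(H,\Omega)\leq\prod_ik(b_i)\mu(b_i)\leq|D\cap N|.$$
Thus $k(B)\leq|D|$ by Step 4, a contradiction. \hfill$\Box$

\section{Comments on computations}\label{s:comp}

No new machine computation is used in this paper. The entries of Table \ref{tab} for classical groups of small rank are coefficients of the products in the proof of Lemma \ref{eta}. For example, in type $A^\varepsilon_{n-1}$ with $q\equiv-\varepsilon\pmod4$, the weights $u_1,\ldots,u_7$ are $2,8,6,32,10,24,14$, and the coefficients for $2\leq n\leq7$ are $12,30,156,370,1568,3806$. In type $B_4$, the signed cycle types with an even and an odd number of negative cycles contribute $700$ and $392$, and the two types that split in $W(D_4)$ contribute a further $96$. The three infinite products, which we bounded by $3$, $11$ and $9$, are approximately $2.90$, $10.80$ and $8.92$.

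The class numbers and element orders of small groups are taken from \cite{Atlas,FG}, and the data on Weyl groups and unipotent characters from \cite{Car}. The results that we quote from \cite[\S2]{Mal} for sporadic groups and exceptional covering groups were obtained there from character tables.

\end{document}
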